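\documentclass[12pt,a4paper]{amsproc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[text={6in,8.5in},centering]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\FpBL}{\operatorname{FpBL}}
\newcommand{\FpBLp}{\operatorname{FpBL}^{(p)}}
\newenvironment{claimproof}{\begin{proof}[Proof of the Claim]\renewcommand{\qedsymbol}{$\blacksquare$}}{\end{proof}}

\title[Complete metrizable fields]{Complete metrizable fields and the Gelfand--Mazur problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
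We show that the Gelfand--Mazur theorem fails for complete metrizable topological algebras, which answers a question going back to \.Zelazko. The examples come from quasi-norms on the symmetric algebra of a quasi-Banach space that are multiplicative up to constants depending only on the degree. We obtain such quasi-norms from free quasi-Banach lattices, and deduce the following: (1) There is a separable, infinite-dimensional complex F-algebra which is a field. (2) Every real or complex quasi-Banach space is isomorphic to a closed subspace of an F-algebra which is a field. (3) There is a non-commutative, infinite-dimensional real F-algebra in which every non-zero element is invertible.
\end{abstract}

\maketitle

\section{Introduction}

The Gelfand--Mazur theorem \cite{mazur,gelfand} states that $\C$ is the only complex Banach algebra in which every non-zero element is invertible. Its usual proof applies a continuous functional to the resolvent and then invokes Liouville's theorem, so one may ask how much the result depends on the norm and on local convexity. Arens \cite{arens} extended it to locally convex algebras with continuous inversion. \.Zelazko extended it to complete metrizable locally convex algebras \cite{zel-B0} and to quasi-Banach algebras \cite{zel-lb}. Turpin and Waelbroeck \cite{TW} treated locally pseudoconvex algebras with continuous inversion.

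Some hypothesis is certainly needed. Williamson \cite{williamson} found metrizable algebra topologies on the field $\C(t)$ of rational functions, but they are not complete. One of them is convergence in measure, and its completion $L_0$ is full of zero divisors. The same field also carries a complete algebra topology which is not metrizable \cite{waelbroeck}. This leaves the case of \emph{F-algebras}, those which are both complete and metrizable: \emph{is there a complex F-algebra, other than $\C$, which is a field?} The question goes back to \.Zelazko (see \cite{zel-metric}) and, to the best of our knowledge, it has remained open.

Any example must lack continuous functionals, and this is also the basic difficulty in the theory of \emph{free quasi-Banach lattices} developed by Salguero-Alarc\'on, Tradacete and Trejo-Arroyo \cite{STT}. Their remedy, for a natural quasi-Banach space $E$, is to let the operators from $E$ into $L_p$ play the role of the dual. A lattice expression in vectors of $E$ is then measured by evaluating it at these operators, and a change of density shows that the outcome is stable as $p\to0$. For general $p$-Banach spaces they describe the free quasi-norm through the algebraic dual, following Turpin \cite{turpin}.

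In the present paper we apply this method to polynomial expressions, and we prove that \emph{every quasi-Banach space embeds into an F-algebra which is a field} (Theorem \ref{thm:main}). The two-dimensional space $\C^2$ already answers the question above. The link between the two subjects is that the $L_p$ quasi-norms tend to the geometric mean as $p\to 0$, and the geometric mean is multiplicative. As a result, the free lattice quasi-norm behaves on quotients of polynomials like an absolute value, up to errors controlled by the degree. These errors do no harm if one completes only along sequences that converge very fast compared with their degrees.

Several other ideas are borrowed. The model for our completion is Gonchar's class of functions which can be approximated by rational functions faster than any geometric progression \cite{gonchar}, and Lemma \ref{lem:propagation}(b) is an abstract form of his uniqueness theorem for that class. The language of moderate and negligible sequences is Colombeau's \cite{colombeau}. Dimension-free lower bounds for products of polynomials are known in the normed setting \cite{BBEM,BST}. In Section \ref{sec:general}, the iteration of a lattice quasi-norm is in the spirit of Turpin's work on tensor products \cite{turpin-tensor}, and the use of derivations on an ultrapower is inspired by Erman, Sam and Snowden \cite{ESS}. Our proofs rely only on textbook facts, and whatever we need from these papers or from \cite{STT} is proved below.

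The paper is organized as follows. Section \ref{sec:natural} constructs almost multiplicative quasi-norms on the polynomials over a natural space, with explicit constants, by means of operators into $L_p$. Section \ref{sec:general} does the same for an arbitrary quasi-Banach space by means of the free $p$-Banach lattice. It is not needed for the solution of the Gelfand--Mazur problem. Section \ref{sec:completion} contains the completion procedure, and Section \ref{sec:fields} puts the pieces together. We end with two restrictions that such fields must obey.

\section{Preliminaries}

\subsection{F-algebras}\label{ssec:F}
Throughout, $\K$ stands for $\R$ or $\C$. An \emph{F-space} is a complete metrizable topological vector space, and an \emph{F-algebra} is an F-space with a jointly continuous, associative, bilinear product. We call \emph{F-field} a commutative unital F-algebra in which every non-zero element is invertible. We refer to \cite{KPR} for background, and we use three standard facts.
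\begin{itemize}
\item A decreasing sequence of balanced absorbing sets, each of which contains $V+V$ for some later set $V$, is a base at zero for a vector topology. This topology is metrizable if it is Hausdorff.
\item A bilinear map which is continuous at the origin is continuous.
\item A metrizable topological vector space is complete if it has neighborhoods of zero $W_1,W_2,\dots$ such that $\sum x_i$ converges whenever $x_i\in W_i$ for all $i$.
\end{itemize}
By the Aoki--Rolewicz theorem, every quasi-Banach space has an equivalent \emph{$p$-norm} for some $0<p\le1$, that is, a quasi-norm with $\|x+y\|^p\le\|x\|^p+\|y\|^p$.

\subsection{Two substitutes for the dual space}\label{ssec:dual}
Let $E$ be a $p$-Banach space. We write $\mathcal T$ for the class of all operators $T:E\to L_p(\nu)$ with $\|T\|\le1$, where $\nu$ is any probability measure. We say that $E$ is \emph{$p$-natural} if
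\[ \|x\|=\sup_{T\in\mathcal T}\|Tx\|_p \qquad (x\in E).\]
For real spaces this agrees with the lattice-theoretic definition, by \cite[Proposition 4.1]{STT}. Banach spaces are $1$-natural, and subspaces of $L_p$ are $p$-natural. On the other hand, some quasi-Banach spaces admit no non-zero operator into any $L_p$ (see \cite{kalton}).

For those we use the algebraic dual $E^\sharp$. Put $\delta_x(\omega)=\omega(x)$ for $x\in E$ and $\omega\in E^\sharp$. Given any function $f:E^\sharp\to[0,\infty)$, let
\[ \|f\|_*=\inf\Big\{\Big(\sum_{k=1}^r\|x_k\|^p\Big)^{1/p}: f\le\sum_{k=1}^r|\delta_{x_k}|\Big\}\in[0,\infty].\]
This is the formula for the quasi-norm of the free $p$-Banach lattice $\FpBL[E]$ given in \cite[Remark 3.2]{STT}. It is monotone and positively homogeneous, and it satisfies $\|f+g\|_*^p\le\|f\|_*^p+\|g\|_*^p$. The next observation is due to Turpin \cite{turpin}.

\begin{lemma}\label{lem:turpin}
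For every $x\in E$ we have $\big\||\delta_x|\big\|_*=\|x\|$.
\end{lemma}
\begin{proof}
The inequality $\le$ is obvious. If $|\delta_x|\le\sum_{k=1}^r|\delta_{x_k}|$, then $(\omega(x_k))_k\mapsto\omega(x)$ is a well-defined functional of norm at most one on a subspace of $\ell_1^r$. Extending it to $\ell_1^r$, we find scalars $|t_k|\le1$ with $x=\sum t_kx_k$. Hence $\|x\|^p\le\sum\|x_k\|^p$.
\end{proof}

\subsection{The symmetric algebra}
Let $S(E)=\bigoplus_{n\ge0}S^n(E)$ be the algebraic symmetric algebra of $E$, that is, the ring of polynomials whose variables are the vectors of a Hamel basis of $E$. It is a unique factorization domain, with $S^0(E)=\K$ and $S^1(E)=E$.

\begin{defi}\label{def:mult}
A \emph{multiplicative system} on $E$ consists of a quasi-norm $\|\cdot\|$ on each $S^n(E)$, equal to the modulus on $\K$ and to the given quasi-norm on $E$, together with constants $1\le C_0\le C_1\le\cdots$ such that
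\begin{align*}
&\|P+Q\|\le C_n\max\{\|P\|,\|Q\|\} && \text{for } P,Q\in S^n(E),\\
&C_{n+m}^{-1}\|P\|\|Q\|\le\|PQ\|\le C_{n+m}\|P\|\|Q\| && \text{for } P\in S^n(E),\ Q\in S^m(E).
\end{align*}
\end{defi}

\section{Polynomials over a natural space}\label{sec:natural}

Let $E$ be $p$-natural. Every $T:E\to L_p(\nu)$ in $\mathcal T$ extends to a unital algebra homomorphism $\widehat T:S(E)\to L_0(\nu)$. For $P\in S^n(E)$ with $n\ge1$ we define
\begin{equation}\label{eq:natural}
\|P\|=\sup_{T\in\mathcal T}\|\widehat TP\|_{p/n}.
\end{equation}
In the real case, the representation theorem of \cite[Section 4]{STT} says that $\|P\|^{1/n}$ is the quasi-norm of $|P|^{1/n}$ in the free $p$-convex lattice $\FpBLp[E]$.

\begin{thm}\label{thm:natural}
Formula \eqref{eq:natural} defines a multiplicative system on $E$. Moreover, with $\gamma=2^{1+1/p}$, all $P\in S^n(E)$ and $Q\in S^m(E)$ satisfy
\begin{equation}\label{eq:product}
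\gamma^{-(n+m)}\|P\|\|Q\|\le\|PQ\|\le\|P\|\|Q\|.
\end{equation}
\end{thm}

We need two lemmas. The first is a change of density, which shows that the exponent $p/n$ in \eqref{eq:natural} can be lowered at no cost.

\begin{lemma}\label{lem:density}
Let $P\in S^n(E)$ with $n\ge1$, let $T\in\mathcal T$, and suppose that $a=\|\widehat TP\|_{p/n}$ is positive and finite. Then there is $U\in\mathcal T$ with $|\widehat UP|=a$ almost everywhere.
\end{lemma}
\begin{proof}
Put $h=(|\widehat TP|/a)^{1/n}$. Then $h^p\,d\nu$ is a probability measure on $\{h>0\}$. The operator $Ux=(Tx)/h$ maps $E$ into $L_p(h^p\,d\nu)$ with norm at most one, and $\widehat UP=(\widehat TP)/h^n$.
\end{proof}

\begin{lemma}\label{lem:jensen}
If $\Phi$ is a homogeneous complex polynomial of degree $n\geq 1$ in two variables, then
\[\exp\Big(\frac1{2\pi}\int_0^{2\pi}\log|\Phi(\cos\theta,\sin\theta)|\,d\theta\Big)\ge2^{-n}\max\{|\Phi(1,0)|,|\Phi(0,1)|\}.\]
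\end{lemma}
\begin{proof}
The left-hand side is multiplicative and $\Phi$ is a product of linear forms, so we may assume that $\Phi(\xi,\eta)=\alpha\xi+\beta\eta$. Then
\[\Phi(\cos\theta,\sin\theta)=\tfrac12(\alpha-i\beta)e^{i\theta}+\tfrac12(\alpha+i\beta)e^{-i\theta}.\]
By Jensen's formula, the left-hand side equals $\frac12\max\{|\alpha+i\beta|,|\alpha-i\beta|\}$, which is at least $\frac12\max\{|\alpha|,|\beta|\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:natural}]
For $n=1$ we recover the quasi-norm of $E$, because $E$ is $p$-natural. H\"older's inequality gives the upper bound in \eqref{eq:product}. In $S^n(E)$ we have $\|P+Q\|^{p/n}\le\|P\|^{p/n}+\|Q\|^{p/n}$. These facts show that $\|P\|$ is always finite, and that $\|P+Q\|\le\gamma^n\max\{\|P\|,\|Q\|\}$.

Let us check that $\|P\|>0$ when $P\neq0$. Write $P=\pi(x_1,\dots,x_r)$, where $\pi$ is a non-zero homogeneous polynomial and $x_1,\dots,x_r\in E$ are linearly independent. For $T\in\mathcal T$, consider the random vector $\xi_T=(Tx_1,\dots,Tx_r)$. Since $\mathcal T$ separates the points of $E$, the essential ranges of the vectors $\xi_T$ together span $\K^r$. Choose a basis $u_1,\dots,u_r$ of $\K^r$ and $T_1,\dots,T_r\in\mathcal T$ such that $u_i$ lies in the essential range of $\xi_{T_i}$. Choose also scalars $t_i$ with $\sum|t_i|^p\le1$ and $\pi(\sum t_iu_i)\ne0$. The operator $T=\sum t_iT_i$, defined on the product of the $r$ probability spaces, belongs to $\mathcal T$, and $\sum t_iu_i$ lies in the essential range of $\xi_T$. Hence $\widehat TP=\pi(\xi_T)\neq0$.

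We turn to the lower bound in \eqref{eq:product}, where we may assume that $n,m\ge1$ and $P,Q\neq 0$. By Lemma \ref{lem:density}, there are $T_1,T_2\in\mathcal T$ such that $|\widehat T_1P|=a$ and $|\widehat T_2Q|=b$ almost everywhere, with $a$ and $b$ as close as we wish to $\|P\|$ and $\|Q\|$. On the product of the two probability spaces and the normalized interval $[0,2\pi]$, define
\[Tx(\omega_1,\omega_2,\theta)=2^{-1/p}\big(T_1x(\omega_1)\cos\theta+T_2x(\omega_2)\sin\theta\big).\]
Then $T\in\mathcal T$. For almost every $(\omega_1,\omega_2)$ we have
\[\widehat TP=2^{-n/p}\,\Phi(\cos\theta,\sin\theta),\qquad \widehat TQ=2^{-m/p}\,\Psi(\cos\theta,\sin\theta),\]
where $\Phi$ and $\Psi$ are homogeneous polynomials of degrees $n$ and $m$ with $|\Phi(1,0)|=a$ and $|\Psi(0,1)|=b$. By Lemma \ref{lem:jensen}, the geometric mean of $|\widehat T(PQ)|$ in the variable $\theta$ is at least $\gamma^{-(n+m)}ab$. The geometric mean is dominated by every $L_s$ quasi-norm. Taking $s=p/(n+m)$ and integrating in $(\omega_1,\omega_2)$, we obtain $\|PQ\|\ge\gamma^{-(n+m)}ab$. Thus Definition \ref{def:mult} holds with $C_n=2\gamma^n$.
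\end{proof}

\section{Polynomials over an arbitrary quasi-Banach space}\label{sec:general}

Let now $E$ be any $p$-Banach space. For $\omega\in E^\sharp$, let $\partial_\omega$ be the $\K$-linear derivation of $S(E)$ with $\partial_\omega x=\omega(x)$ for $x\in E$. It lowers degrees by one. Starting from the modulus on $S^0(E)$, we define recursively, for $P\in S^n(E)$ with $n\geq1$,
\begin{equation}\label{eq:general}
f_P(\omega)=\|\partial_\omega P\|,\qquad \|P\|=\|f_P\|_*.
\end{equation}

\begin{thm}\label{thm:general}
Formula \eqref{eq:general} defines a multiplicative system on $E$.
\end{thm}

We begin with everything except the lower bound for products.

\begin{lemma}\label{lem:upper}
Formula \eqref{eq:general} defines a quasi-norm on each $S^n(E)$, which is the given one for $n=1$. Moreover, $\|PQ\|\le C\|P\|\|Q\|$ for homogeneous $P$ and $Q$, where $C$ depends only on $p$ and on their degrees.
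\end{lemma}
\begin{proof}
The case $n=1$ is Lemma \ref{lem:turpin}. Let $n\ge2$, and assume that the statement holds in total degree less than $n$. Below, $C$ denotes constants depending only on $n$ and $p$. For $P,Q\in S^n(E)$ we have $f_{\lambda P}=|\lambda|f_P$ and $f_{P+Q}\le C(f_P+f_Q)$, which give homogeneity and the quasi-triangle inequality. If $P$ and $Q$ have positive degrees adding up to $n$, the Leibniz rule gives
\[f_{PQ}\le C\big(\|Q\|f_P+\|P\|f_Q\big),\]
and therefore $\|PQ\|\le C\|P\|\|Q\|$. Such products span $S^n(E)$, so \eqref{eq:general} is finite.

Finally, let $P\in S^n(E)$ be a non-zero polynomial in linearly independent vectors $x_1,\dots,x_r$. Then $\partial_\omega P=\sum\omega(x_i)P_i$, where the partial derivatives $P_i$ are not all zero. Their span is a finite-dimensional quasi-normed space, so it carries a non-zero linear functional $\ell$ of norm at most one. The vector $x=\sum\ell(P_i)x_i$ is non-zero, and $f_P(\omega)\ge|\ell(\partial_\omega P)|=|\delta_x(\omega)|$. Hence $\|P\|\ge\|x\|>0$.
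\end{proof}

The derivations $\partial_\omega$ are in general discontinuous. The lattice structure nevertheless provides one that behaves well on a few prescribed polynomials.

\begin{lemma}\label{lem:selection}
Let $R_0,R_1,R_2$ be homogeneous elements of $S(E)$, where $R_0$ is non-zero and has positive degree. Then there is $\omega\in E^\sharp$ such that
\[\|\partial_\omega R_0\|=\|R_0\|\qquad\text{and}\qquad\|\partial_\omega R_i\|\le2^{1+1/p}\|R_i\|\quad(i=1,2).\]
\end{lemma}
\begin{proof}
If $R_i$ is a scalar there is nothing to prove for it, and we replace it by $R_0$. So we may assume that all three have positive degree and quasi-norm one. The function $g=f_{R_1}+f_{R_2}$ has $\|g\|_*\le2^{1/p}$, while $\|f_{R_0}\|_*=1$. By monotonicity, there is $\omega$ with $g(\omega)<2^{1+1/p}f_{R_0}(\omega)$. Now rescale $\omega$ so that $f_{R_0}(\omega)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
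Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. Let $\mathcal A^n$ be the space of bounded sequences in $S^n(E)$, modulo those which tend to zero along $\mathcal U$. By Lemma \ref{lem:upper}, $\mathcal A=\bigoplus_n\mathcal A^n$ is a commutative graded algebra with $\mathcal A^0=\K$. If the lower bound for products failed for some pair of degrees, there would be normalized $P_i,Q_i$ of those degrees with $\|P_iQ_i\|\to0$. It is therefore enough to show that a product of two non-zero homogeneous elements of $\mathcal A$ is never zero.

\begin{claim}\label{cl:derive}
Let $P,Q\in\mathcal A$ be homogeneous, with $P^aQ=0$ for some $a\ge1$. Suppose that one of them, which we call $R$, is non-zero and has positive degree. Then there are $P',Q'\in\mathcal A$, whose degrees are one less than those of $P$ and $Q$ (with $\mathcal A^{-1}=0$), such that $R'\ne0$ and
\[aP^{a-1}P'Q+P^aQ'=0.\]
\end{claim}
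\begin{claimproof}
Choose representatives $(P_i)$ and $(Q_i)$ so that every $R_i$ is non-zero. Apply Lemma \ref{lem:selection} to the three polynomials $P_i$, $Q_i$ and $P_i^aQ_i$, with $R_i$ as the distinguished one, and let $\omega_i$ be the resulting functional. The sequences $(\partial_{\omega_i}P_i)$ and $(\partial_{\omega_i}Q_i)$ are bounded, and we let $P'$ and $Q'$ be their classes. Then $R'\ne0$. Moreover, $\partial_{\omega_i}(P_i^aQ_i)$ tends to zero along $\mathcal U$, and the Leibniz rule gives the identity.
\end{claimproof}

We show by induction on $n$ that no non-zero $P\in\mathcal A^n$ annihilates a non-zero homogeneous element. This is clear for $n=0$. Suppose that it holds for $n-1$ and fails for some $P\in\mathcal A^n$. Among the non-zero homogeneous elements annihilated by some power $P^a$, choose $Q$ of least degree. If this degree is positive, we apply the Claim with $R=Q$ and multiply the identity by $P$. We get $P^{a+1}Q'=0$ with $Q'\ne0$, which contradicts the choice of $Q$.

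Hence $Q$ is a scalar and $P$ is nilpotent. Let $a\geq 2$ be least with $P^a=0$. The Claim, applied with $Q=1$ and $R=P$, gives $P'P^{a-1}=0$, where $P'\in\mathcal A^{n-1}$ and $P^{a-1}$ are both non-zero. This contradicts the induction hypothesis.
\end{proof}

\section{Completing a field with an approximate valuation}\label{sec:completion}

The quasi-norms just constructed will give rise to the following structure on a field of fractions. One should think of $e^{-v(x)}$ as the size of $x$.

\begin{defi}\label{def:val}
Let $F$ be a field containing $\K$. An \emph{approximate valuation} on $F$ is a pair of functions $\deg:F\to\{0,1,2,\dots\}$ and $v:F\to\R\cup\{+\infty\}$ with the following properties, where $x,y\in F$, $\lambda\in\K$ and $F_j=\{x\in F:\deg x\le2^j\}$.
\begin{enumerate}
\item $\deg\lambda=0$, and both $\deg(x+y)$ and $\deg(xy)$ are at most $\deg x+\deg y$.
\item $v(x)=+\infty$ if and only if $x=0$, and $v(\lambda x)=v(x)-\log|\lambda|$.
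\item If $x\ne0$, then $\deg(x^{-1})=\deg x$ and $v(x^{-1})=-v(x)$.
\item For every $j\ge0$ there is a constant $A_j$ such that, for $x,y\in F_j$,
\[v(x+y)\ge\min\{v(x),v(y)\}-A_j,\qquad v(xy)\ge v(x)+v(y)-A_j.\]
\end{enumerate}
\end{defi}

Note that $v(1)=0$, and that sums and products of two elements of $F_j$ lie in $F_{j+1}$. Enlarging the constants, we always assume that
\[A_0\ge1\qquad\text{and}\qquad A_{j+1}\ge10A_j.\]

\begin{thm}\label{thm:completion}
Let $F$ be a field with an approximate valuation. Then $F$ is a dense subfield of an F-field $\widehat F$ over $\K$ with continuous inversion. Moreover, a sequence $(x_n)$ of bounded degree in $F$ tends to zero in $\widehat F$ if and only if $v(x_n)\to+\infty$.
\end{thm}

For a sequence $s=(s_j)_{j\ge0}$ in $F$ we write $\Delta s_j=s_{j+1}-s_j$. Part (b) of the next lemma says that a rapidly convergent sequence cannot become small once it has failed to be so. This is what rules out zero divisors.

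\begin{lemma}\label{lem:propagation}
Let $i,r\ge0$ and $l\ge r+2$, and suppose that $s_j\in F_{j+r}$ for all $j\ge i$.
\begin{enumerate}
\item[(a)] If $v(s_i)\ge-A_{i+l}$ and $v(\Delta s_j)\ge-A_{j+l}$ for all $j\ge i$, then $v(s_j)\ge-A_{j+l}$ for all $j\ge i$.
\item[(b)] If $v(s_i)\le A_{i+l}$ and $v(\Delta s_j)\ge A_{j+l+1}$ for all $j\ge i$, then $v(s_j)\le A_{j+l}$ for all $j\ge i$.
\end{enumerate}
\end{lemma}
\begin{proof}
We argue by induction on $j$, noting that $s_j$, $s_{j+1}$ and $\Delta s_j$ lie in $F_{j+l}$. For (a),
\[v(s_{j+1})\ge\min\{v(s_j),v(\Delta s_j)\}-A_{j+l}\ge-2A_{j+l}\ge-A_{j+l+1}.\]
For (b), the identity $s_j=s_{j+1}-\Delta s_j$ gives
\[\min\{v(s_{j+1}),v(\Delta s_j)\}\le v(s_j)+A_{j+l}\le2A_{j+l}<v(\Delta s_j).\]
Hence $v(s_{j+1})\le2A_{j+l}\le A_{j+l+1}$.
\end{proof}

\subsection{The field}
Call a sequence $s$ in $F$ \emph{moderate} if there is $r\geq0$ such that $s_j\in F_{j+r}$ and $v(s_j)\ge-A_{j+r}$ for all $j$. Call a moderate sequence \emph{negligible} if, for every $k$, we have $v(s_j)\ge A_{j+k}$ for all large $j$. By Definition \ref{def:val}, the moderate sequences form an algebra $\mathcal M$ under termwise operations, and the negligible ones form an ideal $\mathcal N$, which contains the finitely supported sequences. The shift $(s_j)\mapsto(s_{j+1})$ preserves $\mathcal M$ and $\mathcal N$, so it induces a unital endomorphism $\sigma$ of $\mathcal M/\mathcal N$. We define
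\[\widehat F=\{x\in\mathcal M/\mathcal N:\sigma x=x\}.\]
This is a commutative algebra. It contains $F$, identified with the classes of the constant sequences.

The elements of $\widehat F$ are the classes $[s]$ of the moderate sequences $s$ for which $\Delta s$ is negligible. We call such sequences \emph{rapid}. By Lemma \ref{lem:propagation}(a), applied with $i=0$ and $l$ large, a sequence $s$ is rapid as soon as the following two conditions hold: there is $r$ with $s_j\in F_{j+r}$ for all $j$, and for every $k$ we have $v(\Delta s_j)\ge A_{j+k}$ for all large $j$. Observe also that \emph{delaying} a rapid sequence, that is, inserting finitely many zeros at its beginning, gives a rapid sequence with the same class.

\begin{lemma}\label{lem:field}
$\widehat F$ is a field.
\end{lemma}
\begin{proof}
Let $s$ be rapid and not negligible, with $s_j\in F_{j+r}$ for all $j$. There is $l\ge r+2$ such that $v(s_j)\le A_{j+l}$ for infinitely many $j$. We also have $v(\Delta s_j)\ge A_{j+l+1}$ for all large $j$. By Lemma \ref{lem:propagation}(b), there is $i$ such that $v(s_j)\le A_{j+l}$ for all $j\ge i$. Put $t_j=s_j^{-1}$ for $j\ge i$, and $t_j=0$ otherwise. Then $t$ is moderate and $[s][t]=1$. Since $\sigma$ fixes $[s]$, it also fixes its inverse $[t]$.
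\end{proof}

\subsection{The topology}
For $k\geq1$, call a rapid sequence $s$ \emph{$k$-small} if $s_0=0$ and
\[s_j\in F_j,\qquad v(\Delta s_j)\ge A_{j+k}\qquad\text{for all } j\geq 0.\]
Let $V_k\subset\widehat F$ be the set of classes of $k$-small sequences. These sets are balanced and decrease with $k$. Delaying by $r$ places, we see that for every rapid $s$ with $s_0=0$,
\begin{equation}\label{eq:delay}
s_j\in F_{j+r}\ \text{ and }\ v(\Delta s_j)\ge A_{j+k+r}\ \text{ for all } j\quad\Longrightarrow\quad[s]\in V_k.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:completion}]
Each $V_k$ is absorbing. Indeed, let $s$ be rapid, with $s_j\in F_{j+r}$ and, as we may assume, $s_0=0$. The inequality in \eqref{eq:delay} fails for only finitely many $j$, so it holds for all $j$ once $s$ is multiplied by a small scalar.

\begin{claim}\label{cl:ring}
For $k\ge2$ we have $V_{k+2}+V_{k+2}\subset V_k$ and $V_{k+2}\cdot V_{k+2}\subset V_k$.
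\end{claim}
\begin{claimproof}
Let $s$ and $t$ be $(k+2)$-small. Then $s_j+t_j$ and $s_jt_j$ lie in $F_{j+1}$, while $\Delta s_j$ and $\Delta t_j$ lie in $F_{j+2}$. Thus
\[v(\Delta(s+t)_j)\ge A_{j+k+2}-A_{j+2}\ge A_{j+k+1}.\]
By Lemma \ref{lem:propagation}(a), both $v(s_j)$ and $v(t_j)$ are at least $-A_{j+2}$. In the identity $\Delta(st)_j=(\Delta s_j)\,t_{j+1}+s_j\,\Delta t_j$, each summand therefore lies in $F_{j+3}$ and has valuation at least $A_{j+k+2}-A_{j+3}-A_{j+2}$. Hence
\[v(\Delta(st)_j)\ge A_{j+k+2}-3A_{j+3}\ge A_{j+k+1}.\]
In both cases we conclude by \eqref{eq:delay} with $r=1$.
\end{claimproof}

It follows that the sets $V_k$ form a base at zero for a vector topology on $\widehat F$ in which multiplication is jointly continuous.

\begin{claim}\label{cl:inverse}
If $k\ge3$ and $x\in V_{k+1}$, then $1+x\neq0$ and $(1+x)^{-1}\in1+V_k$.
\end{claim}
\begin{claimproof}
Let $s$ be a $(k+1)$-small representative of $x$, and put $u_j=1+s_j\in F_j$. Since $v(u_0)=0$, Lemma \ref{lem:propagation}(b) gives $v(u_j)\le A_{j+2}$ for all $j$. In particular $u_j\neq0$, and we may put $t_j=u_j^{-1}-1\in F_j$. Then $t_0=0$ and $\Delta t_j=-(\Delta s_j)\,u_j^{-1}u_{j+1}^{-1}$, so that
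\[v(\Delta t_j)\ge v(\Delta s_j)-A_{j+2}-A_{j+3}-A_{j+1}-A_{j+2}\ge v(\Delta s_j)-2A_{j+3}.\]
This shows that $t$ is rapid and $k$-small. Clearly $(1+x)(1+[t])=1$.
\end{claimproof}

So inversion is continuous at $1$, and hence at every non-zero point. The Claim also shows that $1\notin V_4$. The closure of $\{0\}$ is thus a proper ideal of the field $\widehat F$, which means that the topology is Hausdorff, and hence metrizable.

\begin{claim}\label{cl:complete}
If $x_i\in V_{2i}$ for all $i\ge1$, then $\sum x_i$ converges in $\widehat F$.
\end{claim}
\begin{claimproof}
Let $s^i$ be a $2i$-small representative of $x_i$, extended by zero to negative indices. For $I\ge0$, put
\[w^I_j=\sum_{1\le i\le I}s^i_{j-i},\qquad t^I_j=\sum_{i>I}s^i_{j-i}.\]
Both sums are finite and lie in $F_j$, and $t^I_0=0$. The sequence $w^I$ is rapid and represents $x_1+\dots+x_I$.

Let $I\ge1$. We have $\Delta t^I_j=\sum_{I<i\le j}\Delta s^i_{j-i}$, where the $i$-th term has degree at most $3\cdot2^{j-i}$ and valuation at least $A_{j+i}\ge A_{j+I+1}$. Add these terms in order of decreasing $i$. When the $i$-th term is added, both it and the preceding partial sum lie in $F_{j-i+2}$, so this step loses at most $A_{j-i+2}$. The total loss is at most $2A_{j+1}$, and therefore
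\begin{equation}\label{eq:tail}
v(\Delta t^I_j)\ge A_{j+I+1}-2A_{j+1}\ge A_{j+I}\qquad(j\ge0).
\end{equation}
Since $t^0=w^I+t^I$, for each $I\ge3$ we get $v(\Delta t^0_j)\ge A_{j+I}-A_{j+2}\ge A_{j+I-1}$ for all large $j$. Thus $t^0$ is rapid. Then so is $t^I=t^0-w^I$, and it is $I$-small by \eqref{eq:tail}. In other words, $[t^0]-(x_1+\dots+x_I)\in V_I$ for all $I\geq1$.
\end{claimproof}

Hence $\widehat F$ is complete, and it is an F-field by Lemma \ref{lem:field}. To see that $F$ is dense, let $s$ be rapid with $s_j\in F_{j+r}$. The element $[s]-s_i$ is represented by the sequence which vanishes for $j\le i$ and equals $s_j-s_i\in F_{j+r+1}$ for $j\ge i$. Given $k$, it follows from \eqref{eq:delay} that $[s]-s_i\in V_k$ for all large $i$.

It remains to prove the last assertion. Fix $i\ge1$. If $x\in F_i$ and $v(x)\ge A_{i+k}$, then $x\in V_k$, as is shown by the sequence which vanishes for $j<i$ and equals $x$ for $j\geq i$. This gives one implication. For the other, suppose that $x_n\in F_i$ tends to zero while $v(x_n)$ is bounded above along a subsequence. Along it, $x_n^{-1}\in F_i$ and $v(x_n^{-1})$ is bounded below, so there is a scalar $\lambda\ne0$ with $\lambda x_n^{-1}\in V_6$ throughout. But $\lambda^{-1}x_n\in V_6$ for large $n$. Then $1\in V_6\cdot V_6\subset V_4$, a contradiction.
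\end{proof}

\section{The F-field generated by a quasi-Banach space}\label{sec:fields}

Let $E$ be a quasi-Banach space with a multiplicative system, and consider the field
\[F=\{P/Q:\ P,Q\in S^n(E),\ Q\neq0,\ n\ge0\}.\]
Divisors of non-zero homogeneous polynomials are homogeneous. Hence every $x\in F$ can be written in lowest terms as $P/Q$, with $P$ and $Q$ homogeneous of the same degree and unique up to a common scalar (we write $0=0/1$). Let $\deg x$ be this degree, and put
\[M(x)=\frac{\|P\|}{\|Q\|},\qquad v(x)=-\log M(x).\]

\begin{lemma}\label{lem:fractions}
The pair $(\deg,v)$ is an approximate valuation on $F$, and Definition \ref{def:val}(4) holds for any $A_j\geq5\log C_{2^{j+1}}$. Moreover, if $x=P'/Q'$ with $P',Q'\in S^n(E)$, then $\deg x\le n$ and
\begin{equation}\label{eq:any}
C_n^{-2}M(x)\le\frac{\|P'\|}{\|Q'\|}\le C_n^2M(x).
\end{equation}
\end{lemma}
\begin{proof}
If $P/Q$ is the expression of $x$ in lowest terms, then $P'=PR$ and $Q'=QR$ for some non-zero homogeneous $R$. So \eqref{eq:any} follows from Definition \ref{def:mult}. Properties (1)--(3) of Definition \ref{def:val} are now clear. For (4), write $x=P/Q$ and $y=R/S$ in lowest terms, and let $n=\deg x+\deg y$. Then
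\begin{align*}
M(xy)&\le C_n^2\,\frac{\|PR\|}{\|QS\|}\le C_n^4\,M(x)M(y),\\[1mm]
M(x+y)&\le C_n^2\,\frac{\|PS+RQ\|}{\|QS\|}\le C_n^5\max\{M(x),M(y)\}.\qedhere
\end{align*}
\end{proof}

\begin{thm}\label{thm:main}
Let $E$ be a quasi-Banach space over $\K$ of dimension at least two. Then $E$ is isomorphic to a closed subspace of an infinite-dimensional F-field $K$ over $\K$, which has continuous inversion and satisfies $\dens K=\dens E$.
\end{thm}
\begin{proof}
After renorming, $E$ is a $p$-Banach space. It carries a multiplicative system by Theorem \ref{thm:general}; if $E$ is $p$-natural we use Theorem \ref{thm:natural} instead. Let $K=\widehat F$ be the F-field given by Lemma \ref{lem:fractions} and Theorem \ref{thm:completion}.

Fix $e\in E$ with $\|e\|=1$, and define a linear map $J:E\to F$ by $Jx=x/e$. Then $\deg Jx\le1$, and $M(Jx)$ is equivalent to $\|x\|$ by \eqref{eq:any}. By the last assertion of Theorem \ref{thm:completion}, $Jx_n\to0$ in $K$ if and only if $\|x_n\|\to0$. So $J$ is an isomorphic embedding, and its range is closed because $E$ is complete. If $x\notin\K e$, then $Jx$ is transcendental over $\K$, so $K$ is infinite-dimensional.

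Finally, $P/Q=(P/e^n)/(Q/e^n)$, so $F$ is generated as a field by $J(E)$, which contains $\K$. If $D$ is dense in $E$, then the closure of the subfield generated by $J(D)$ is a subfield containing $J(E)$, and hence it equals $K$. This gives $\dens K\le\dens E$, and the reverse inequality is clear.
\end{proof}

For $E=\C^2$ the field $F$ is $\C(t)$, and we obtain the answer to \.Zelazko's question.

\begin{cor}\label{cor:GM}
The Gelfand--Mazur theorem fails for F-algebras: $\C(t)$ is a dense subfield of a separable complex F-algebra which is a field.
\end{cor}

In this algebra every non-scalar element has empty spectrum, and $\{0\}$ is a closed maximal ideal of infinite codimension. Taking $E=C[0,1]$ instead, we obtain a single separable F-field which contains an isomorphic copy of every separable Banach space.

Over the reals, Mazur's theorem says that the only normed division algebras are $\R$, $\C$ and the quaternions $\mathbb H$. The positivity built into formula \eqref{eq:natural} yields non-commutative counterexamples to its analogue for F-algebras.

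\begin{cor}\label{cor:real}
Let $E$ be a real $p$-natural space of dimension at least two, and let $K$ be the F-field obtained from \eqref{eq:natural}. Then $-1$ is not a sum of squares in $K$. Consequently, $\mathbb H\otimes_\R K$ is a non-commutative, infinite-dimensional real F-algebra in which every non-zero element is invertible.
\end{cor}
\begin{proof}
Fix $m\le2^c$, and let $y_1,\dots,y_m\in F_j$. Using a common denominator, write
\[1+\sum_{i=1}^m y_i^2=\frac{Q^2+\sum_i P_i^2}{Q^2},\]
where numerator and denominator have degree $n\le2^{j+c+1}$. For every $T\in\mathcal T$ we have $\widehat T(Q^2+\sum P_i^2)\ge\widehat T(Q^2)\geq 0$, and hence $\|Q^2+\sum P_i^2\|\ge\|Q^2\|$. By \eqref{eq:any},
\[v\Big(1+\sum_{i=1}^m y_i^2\Big)\le2\log C_n\le A_{j+c}.\]
So, if $s^1,\dots,s^m$ are rapid sequences, then $1+\sum_i(s^i)^2$ is not negligible. This proves the first assertion.

The algebra $\mathbb H\otimes_\R K$, identified with $K^4$, is an F-algebra. If $q$ is a non-zero element of it, then $q\bar q=\bar qq$ is a sum of four squares of elements of $K$, not all zero. This sum is non-zero by the first assertion, so $q$ is invertible.
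\end{proof}

\section{Further remarks and questions}

\subsection{Which F-spaces embed into F-fields?}
Theorem \ref{thm:main} does not extend to all F-spaces. Let $K$ be an F-field with continuous inversion, and let $V$ be a closed neighborhood of $1$ with $0\notin V$. Choose a neighborhood $U$ of zero such that $0\notin1+U$ and $(1+U)^{-1}\subset V$. Then $U$ contains no line $\K x$, because
\[(1+nx)^{-1}=\tfrac1n\big(\tfrac1n+x\big)^{-1}\longrightarrow0\qquad (x\neq0).\]
So neither $\K^{\mathbb N}$ nor $L_0[0,1]$ embeds into $K$. We do not know whether the presence of a line in every neighborhood of zero is the only obstruction, even for locally convex spaces.

\subsection{Square roots}
A separable F-field $K$ with continuous inversion and real dimension at least three is never algebraically closed. To see this, note that $K^\times=K\setminus\{0\}$ is a connected and locally path connected Polish group. It is also simply connected: every loop in $K^\times$ is homotopic to a polygonal one, which lies in a punctured finite-dimensional subspace of dimension at least three. If every element were a square, the open mapping theorem for Polish groups would make $x\mapsto x^2$ a connected double cover of $K^\times$, which is impossible. It would be interesting to know which abstract extensions of $\C$ admit the structure of a separable F-field.

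\subsection{Non-commutative examples}
The division algebra of Corollary \ref{cor:real} has dimension four over its center. We leave open whether a division F-algebra can be infinite-dimensional over its center.

\end{document}
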